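\documentclass{amsart}
\usepackage{amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ww}{{\omega^\omega}}
\newcommand{\bG}{\boldsymbol{\Gamma}}
\newcommand{\bD}{\boldsymbol{\Delta}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\TD}{\mathsf{TD}}
\newcommand{\WO}{\mathrm{WO}}
\newcommand{\Env}{\mathbf{Env}}

\title{Turing Determinacy and the Axiom of Determinacy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
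We show in $\ZF+\DC_\R$ that Turing determinacy implies $\AD$ unless there is an inner
model of $\AD_\R$ containing all the reals. Woodin had proved the implication under the
hypothesis $V=L(\R)$. The main step needs no smallness assumption: Turing determinacy
implies $\AD$ as soon as some inductive-like pointclass with the scale property has a
member whose complement is not Suslin. We also show that in the first result Turing
equivalence can be replaced by any countable Borel equivalence relation.
\end{abstract}

\maketitle

\section{Introduction}

Given an equivalence relation $E$ on $2^\omega$ or $\ww$, one can weaken the axiom of
determinacy, $\AD$, by asking only that the $E$-invariant sets be determined. Crone,
Fishman and Jackson \cite{CFJ} raised the general question of when the weak form gives
back the full one. They showed that it does for shift actions of countable groups and for
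uncountable subshifts of finite type, by arranging that a play of an arbitrary game can be
decoded from an equivalence class. The example which motivates the question is out of
reach of that method. When $E$ is Turing equivalence, Martin's cone theorem \cite{Martin}
makes every invariant Borel decoding constant on a cone. The weak axiom is in this case
\emph{Turing determinacy}, $\TD$. Whether $\TD$ implies $\AD$ has been open for more than
fifty years, and the prevailing conjecture is that it does (see \cite{Woodin}).

The known positive results concern sets of a special form. Harrington \cite{Harrington}
settled the analytic case. Woodin proved in $\ZF+\DC_\R$ that $\TD$ implies $\AD$ if
$V=L(\R)$ (see also \cite{Cody}), and later that $\TD$ implies the determinacy of every
Suslin set \cite{Woodin}. Consequences of $\TD$ for arbitrary sets of reals have been
harder to find. Two examples are the continuum hypothesis \cite{Sami} and countable choice
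for reals \cite{PY}. One obstacle is that $\TD$ supplies cones but is not known to supply
pointed perfect trees (compare \cite{PWY}). Thus a Turing reduction which exists at every
point of a cone cannot in general be made uniform.

In this paper we prove the conjecture for every universe of $\ZF+\DC_\R$ which has no
inner model of $\AD_\R$, the determinacy of games with real moves, containing all the
reals. Nothing is assumed about how the sets of reals are defined. In particular, the
theory $\ZF+\DC_\R+\TD+\neg\AD$ has at least the consistency strength of $\AD_\R$, and so
is much stronger than $\AD$ itself. Since $\AD_\R$ implies that $\R^\#$ exists
\cite{Solovay}, it also follows that the hypothesis $V=L(\R)$ in Woodin's theorem can be
weakened to ``$\R^\#$ does not exist.'' We do not settle the conjecture in full.

The new ingredient is a dichotomy which holds with no smallness assumption. Under $\TD$,
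the envelope of a scaled inductive-like pointclass either contains every set of reals or
is a surjective image of $\R$. Under $\AD$ this is immediate from Wadge's lemma. Under
$\TD$ it must be proved without playing any game which involves a set outside the
envelope. We approximate an arbitrary ordinal-valued function from below by unions of
definable sets, and we use pointed trees only for sets already known to be determined.

Several devices are borrowed. Lemma~\ref{lem:coding} adapts Kunen's method of coding sets
of ordinals by means of measures. Lemma~\ref{lem:jump} uses a known soft form of the
Posner--Robinson theorem, much as Slaman and Steel \cite{SS} use that theorem to analyze
order-preserving functions (see also \cite{Lutz}). The theory of envelopes is due to
Martin, Kechris, Woodin and Wilson. The passage from the dichotomy to a model of $\AD_\R$
follows the outline of a core model induction, as in \cite{TW}.

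In \S\ref{sec:td} we state the main theorems. We treat envelopes in \S\ref{sec:env} and
prove the dichotomy in \S\ref{sec:proof}. In \S\ref{sec:adr} we construct the model of
$\AD_\R$, and in \S\ref{sec:cber} we pass to arbitrary countable Borel equivalence
relations.

\section{Turing Determinacy} \label{sec:td}

We write $\R$ for $\ww$ and treat relations on $\omega$ and $\R$ as sets of reals. The
sections of a relation $W$ are $W_u=\{y\colon (u,y)\in W\}$, and $\Phi_e$ is the $e$th
Turing functional. We refer to \cite{Mos} for descriptive set theory and to \cite{Larson}
for $\AD^+$.

A set or function is \emph{invariant} if it is invariant under Turing equivalence. By
\cite{Martin}, $\TD$ holds iff every invariant set contains a cone or is disjoint from
one. Under $\DC+\TD$ the cones generate a countably complete ultrafilter on the invariant
sets, and comparison on a cone prewellorders the invariant ordinal-valued functions. If
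$\DC_\R+\TD$ holds, then $L(A,\R)$ satisfies $\DC+\TD$ for every $A\subseteq\R$.

Our main result is the following.

\begin{theorem} \label{main}
Assume $\ZF+\DC_\R+\TD$. Then either $\AD$ holds, or there is an inner model of
$\ZF+\AD_\R$ which contains all the reals.
\end{theorem}

We will use Woodin's theorem throughout.

\begin{fact}[Woodin \cite{Woodin}] \label{fact:suslin}
Assume $\ZF+\DC_\R+\TD$. Then every Suslin set of reals is determined.
\end{fact}

\begin{definition}
A lightface pointclass $\Gamma$ is \emph{inductive-like} if it is $\omega$-parametrized,
has the prewellordering property, and is closed under recursive substitutions, finite
unions and intersections, and both real quantifiers. We write $\bG$ and $\bD$ for the
associated boldface classes. A \emph{self-justifying system} is a countable family of sets
of reals, closed under complements, each member of which has a scale whose norm relations
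all belong to the family.
\end{definition}

Theorem~\ref{main} comes from repeated use of the next result.

\begin{theorem} \label{gap}
Assume $\ZF+\DC_\R+\TD$, and let $\Gamma$ be inductive-like with the scale property. Then
either $\AD$ holds, or a universal $\Gamma$ set belongs to a self-justifying system. In
particular, if the complement of some $\bG$ set is not Suslin, then $\AD$ holds.
\end{theorem}

We say that $A$ is \emph{countably approximated} by a family $\mathcal{F}$ if for every
countable $\sigma\subseteq\R$ there is an $A'\in\mathcal{F}$ with
$A\cap\sigma=A'\cap\sigma$. The next definition isolates the properties of envelopes which
we need.

\begin{definition} \label{def:system}
An \emph{envelope system} is a family $\langle\cE_z\colon z\in\R\rangle$ of collections of
sets of reals, with union $\cE$, such that:
\begin{enumerate}
\item \label{e1} $\cE_z$ contains the sets recursive in $z$ and is closed under
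substitutions recursive in $z$, Boolean operations and real quantifiers. If
$z\leq_T z'$ then $\cE_z\subseteq\cE_{z'}$.
\item \label{e2} Every set in $\cE$ is determined.
\item \label{e3} Every set countably approximated by $\cE_z$ belongs to $\cE_z$.
\item \label{e4} $\cE_z$ has a wellordering $\leq_z$ such that for every $W\in\cE$ the
relation $\{(u,v)\colon W_u,W_v\in\cE_z\wedge W_u\leq_z W_v\}$ belongs to $\cE$.
\item \label{e5} If $R\in\cE$ has countable sections, then there are wellorderings
$\prec_x$ of $R_x$ such that $\{(x,y,y')\colon y\prec_x y'\}$ belongs to $\cE$.
\end{enumerate}
\end{definition}

The proof of Theorem~\ref{gap} splits into two parts. The first concerns the envelope
$\Env(\Gamma)$, whose definition we recall in \S\ref{sec:env}.

\begin{theorem} \label{thm:env}
Assume $\ZF+\DC+\TD$, and let $\Gamma$ be inductive-like with the scale property. Then
$\Env(\Gamma)$ is the union of an envelope system.
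\end{theorem}

The second is the dichotomy.

\begin{theorem} \label{thm:dich}
Assume $\ZF+\DC+\TD$, and let $\cE$ be the union of an envelope system. Then either $\cE$
contains every set of reals, or there is a surjection from $\R$ onto $\cE$.
\end{theorem}

\section{Envelopes} \label{sec:env}

In this section we prove Theorem~\ref{thm:env}, and we work under its hypotheses. The sets
in $\bG$ are Suslin, and hence determined by Fact~\ref{fact:suslin}.

By Moschovakis's companion theorem \cite[9E]{MosEI} (see \cite{Wilson} for this form),
there is an admissible structure $(M;\in,\vec R)$, with $M$ transitive and $\R\in M$,
having the following properties. The sets in $\Gamma$ are the sets of reals which are
$\Sigma_1$ over $M$, where $\R$ is always allowed as a parameter. The sets of reals in $M$
are those in $\bD$. Finally, $M$ is the union of an increasing $\Delta_1$ sequence
$\langle M_\alpha\colon\alpha<\kappa\rangle$ of transitive members of $M$, where $\kappa$
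is the height of $M$.

Let $\cD_z$ consist of the sets of reals which are $\Delta_1$ over $M$ in $z$ and ordinals.
By $\Sigma$-reflection these are the sets definable over some $M_\alpha$ from $z$ and
ordinals. So $\cD_z$ has an enumeration $\langle D_{z,\alpha}\colon\alpha<\kappa\rangle$
which is $\Delta_1$ uniformly in $z$. Let $\cE_z$ consist of the sets countably
approximated by $\cD_z$. The \emph{envelope} of $\Gamma$ is
$\Env(\Gamma)=\bigcup_z\cE_z$. It contains $\bG$, since a $\Sigma_1$ set is countably
approximated by its versions over the $M_\alpha$.

\begin{fact} \label{fact:env}
Assume $\ZF+\DC_\R$. Let $\Gamma$ be inductive-like with $\bD$ determined.
\begin{enumerate}
\item[(a)] Every set in $\Env(\Gamma)$ is determined.
\item[(b)] If $\Gamma$ has the scale property and there is a fine, countably complete
ultrafilter on the countable subsets of $\Env(\Gamma)$, then a universal $\Gamma$ set
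belongs to a self-justifying system.
\end{enumerate}
\end{fact}

Part (a) is Wilson's form \cite{Wilson} of the Kechris--Woodin transfer theorem. Part (b)
is from \cite{WilsonThesis}; see also \cite[\S5, proof of Lemma 5.5]{TW}.

The next two lemmas are variants of known arguments. We include proofs because we need the
lightface statements.

\begin{lemma} \label{lem:elim}
Let $H(x,\alpha)\subseteq\R$ be a function which is $\Delta_1$ over $M$ in $z$ and
invariant in $x$. Let $g\in M$ be an invariant function from $\R$ to $\kappa$. Then
\[
H_g=\{y\colon y\in H(x,g(x))\text{ for a cone of }x\}
\]
belongs to $\cD_z$.
\end{lemma}

\begin{proof}
Choose $\beta$ with $g\in M_\beta$. Comparison on a cone prewellorders the invariant
ordinal-valued functions in $M_\beta$. This prewellordering is in $M$, so by admissibility
its rank function is in $M$, and both are $\Delta_1$ in $\beta$. Let $\gamma$ be the rank
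of $g$. All functions of rank $\gamma$ yield the same set $H_g$, which is therefore
$\Delta_1$ in $z,\beta,\gamma$.
\end{proof}

\begin{lemma} \label{lem:ctbl}
If $R\in\cE_z$ is countable and $y\in R$, then $\{y\}\in\cD_z$.
\end{lemma}

\begin{proof}
Let $H(x,\alpha)=D_{z,\alpha}\cap\{y'\colon y'\leq_T x\}$. For $x$ in the cone above an
enumeration of $R$ there is an $\alpha$ with $H(x,\alpha)=R$. Let $g(x)$ be the least one,
and let $g$ be $0$ off this cone. Then $g\in M$ by $\Sigma$-replacement, so
$R=H_g\in\cD_z$.

Let $Q\supseteq R$ be the union of the countable members of $\cD_z$. This is a $\Gamma(z)$
set, so it has a regular $\Gamma(z)$-scale $\{\varphi_n\}$. Put $\beta=\varphi_0(y)$ and
$Q_\beta=\{y'\in Q\colon\varphi_0(y')\leq\beta\}$. The restricted norms, with their ranges
collapsed, form a scale on $Q_\beta$. Its tree $S$ is in $M$ and is $\Delta_1$ in
$z,\beta$.

By $\Sigma$-reflection there is a $\gamma<\kappa$ such that $Q_\beta$ is covered by the
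countable sets $D_{z,\alpha}$ with $\alpha<\gamma$. So $Q_\beta$ has a prewellordering in
$\bD$ with countable classes. Since $\bD$ is determined, its members have the Baire
property, and the Kuratowski--Ulam theorem shows that $p[S]=Q_\beta$ has no perfect
subset. Thus the Mansfield--Solovay derivative process on $S$ removes every node. This
process is a positive induction on a member of $M$, so each node is removed before stage
$\kappa$. As usual, $y$ can be read off from one of the derived trees and one of its
nodes. Hence $y$ is $\Delta_1$ in $z$ and ordinals.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:env}]
We check Definition~\ref{def:system}. Clause (\ref{e2}) is Fact~\ref{fact:env}(a), and
(\ref{e3}) is immediate. Everything in (\ref{e1}) is inherited from $\cD_z$, except
closure under real quantifiers. For this, let $A\in\cE_z$, let $\sigma$ be countable, and
put $s=\sigma\cap\exists^\R A$. Let
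\[
H(x,\alpha)=\{y\colon\exists y'\leq_T x\ (y,y')\in D_{z,\alpha}\}.
\]
Fix a cone of reals $x$ which compute witnesses for all members of $s$. On this cone there
is an $\alpha$ with $H(x,\alpha)\cap\sigma=s$. Let $g(x)$ be the least one, and let $g$ be
$0$ elsewhere. Then $g\in M$, so $H_g\in\cD_z$ by Lemma~\ref{lem:elim}, and
$H_g\cap\sigma=s$.

For (\ref{e4}), given $A\in\cE_z$ let $\alpha_A(x)$ be the least $\alpha$ such that
$D_{z,\alpha}$ and $A$ agree on the reals computable from $x$. Put $A\leq_z A'$ iff
$\alpha_A\leq\alpha_{A'}$ on a cone. This is a wellordering, because
$\alpha_A=\alpha_{A'}$ on a cone implies $A=A'$. A subset of $\{y\colon y\leq_T x\}$ is
coded by a real. The statement that such a subset is the trace of some $D_{z,\alpha}$ is
$\Sigma_1$, and so is the comparison of the least indices of two such traces. Hence the
relation in (\ref{e4}) is projective in $W$ and a $\bG$ set.

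For (\ref{e5}), let $R\in\cE_z$ have countable sections. Then $R_x\in\cE_{x\oplus z}$. By
Lemma~\ref{lem:ctbl} we may order the elements $y$ of $R_x$ by the least $\alpha$ with
$D_{x\oplus z,\alpha}=\{y\}$. The resulting relation is the intersection of a $\bG$ set
with $\{(x,y,y')\colon y,y'\in R_x\}$.
\end{proof}

\section{Proof of Theorem~\ref{gap}} \label{sec:proof}

Most of this section is devoted to Theorem~\ref{thm:dich}, which we recall in the form in
which it will be proved.

\begin{theorem*}
Assume $\ZF+\DC+\TD$, and let $\cE$ be the union of an envelope system. If there is no
surjection from $\R$ onto $\cE$, then every set of reals belongs to $\cE$.
\end{theorem*}

We fix the system and assume that there is no such surjection. By (\ref{e1}), a set which
is projective in members of $\cE$ is in $\cE$, and we use this without comment. By
(\ref{e2}), Wadge's lemma and the perfect set theorem hold for sets in $\cE$.

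We first show that sets of ordinals, and then ordinal-valued functions, cannot lead out of
$\cE$.

\begin{lemma} \label{lem:bound}
If $\langle A_x\colon x\in\R\rangle$ is a family of members of $\cE$, then there is a
$W\in\cE$ which has every $A_x$ as a section.
\end{lemma}

\begin{proof}
Let $\ell_u$ be the Lipschitz function coded by $u$. The map
$(x,u)\mapsto\ell_u^{-1}(A_x)$ is not onto $\cE$, so some $B\in\cE$ is not Lipschitz
reducible to any $A_x$. By Wadge's lemma each $A_x$ is Lipschitz reducible to
$\R\setminus B$. Let $W=\{(u,y)\colon\ell_u(y)\notin B\}$.
\end{proof}

\begin{lemma} \label{lem:coding}
Let $z\in\R$ and $W\in\cE$, and let $\cW$ be the set of sections of $W$ which belong to
$\cE_z$. For every $X\subseteq\cW$, the set $X^*=\{u\colon W_u\in X\}$ belongs to $\cE$.
\end{lemma}

\begin{proof}
Call $X\subseteq\cW$ \emph{coded} if $X^*\in\cE$. By (\ref{e4}), $\cW$ is the quotient of
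a prewellordering $\preceq$ in $\cE$. The proof of the coding lemma \cite[7D.5]{Mos} for a
set $X$ uses only games projective in $\preceq$ and $X^*$. So for coded $X$ the sets $X^*$
all lie in one level of the hierarchy of sets projective in $\preceq$. Hence some
$G\in\cE$ has all of them as sections. Put
\[
X_c=\{W_u\colon (c,u)\in G\}\cap\cW.
\]
The coded sets are exactly the sets $X_c$, and they are closed under complements in $\cW$
and countable unions. Fix $z'\geq_T z$ with $W,G\in\cE_{z'}$.

Suppose $X$ is not coded. For each $x$, the union of the sets $X_c\subseteq X$ with
$c\leq_T x$ is coded, and so is a proper subset of $X$. Let $O(x)$ be the $\leq_z$-least
member of $X$ outside this union. The function $O$ is invariant. Let
\[
I=\{c\colon O(x)\in X_c\text{ for a cone of }x\}.
\]
Given countably many reals $c$, by $\TD$ there is one $x$ such that
$c\in I\Leftrightarrow O(x)\in X_c$ for all of them. For fixed $x$ we have
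$O(x)\in\cE_z$, so the set
\[
\{c\colon O(x)\in X_c\}=\{c\colon\exists u\,((c,u)\in G\wedge W_u=O(x))\}
\]
belongs to $\cE_{z'}$. By (\ref{e3}), $I\in\cE_{z'}$.

Let $O'(x)$ be the $\leq_z$-least member of $\cW$ which lies in $X_c$ for all $c\in I$
with $c\leq_T x$. This exists, since $O(x')$ is such a member for large $x'$. The function
$O'$ is invariant, and the relation $W_u=O'(x)$ is in $\cE$. By $\TD$ there is an $x_0$
such that the coded set
\[
Z=\{O'(x)\colon x\geq_T x_0\}
\]
is either contained in $X$ or disjoint from $X$. Write $\cW\setminus Z=X_c$. Then
$c\notin I$, as otherwise $O'(x_0\oplus c)\in X_c\cap Z$. So $O(x)\in Z$ on a cone. Since
$O(x)\in X$, we must have $Z\subseteq X$. But then $O(x)\notin Z$ whenever $x$ computes a
code for $Z$, a contradiction.
\end{proof}

\begin{lemma} \label{lem:interior}
For every $Y\subseteq\R$ and every real $z$, the set
\[
Y^z=\bigcup\{O\in\cE_z\colon O\subseteq Y\}
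\]
belongs to $\cE$.
\end{lemma}

\begin{proof}
For $y\in Y^z$ let $O_y$ be the $\leq_z$-least $O\in\cE_z$ with $y\in O\subseteq Y$. By
Lemma~\ref{lem:bound} the sets $O_y$ are all sections of one $W\in\cE$. Let
$X=\{O_y\colon y\in Y^z\}$. Then $Y^z=\bigcup_{u\in X^*}W_u$, and $X^*\in\cE$ by
Lemma~\ref{lem:coding}.
\end{proof}

A \emph{pointed tree} is a perfect tree $T\subseteq 2^{<\omega}$ which is computable from
each of its branches. The set $[T]$ of branches meets every degree above that of $T$. By
Martin's theorem and (\ref{e2}), every subset of $2^\omega$ which is in $\cE$ and is
cofinal in the Turing degrees contains $[T]$ for some pointed $T$.

Call an arbitrary set $P$ \emph{negligible} if every pointed tree has a pointed subtree
with no branch in $P$. We will use the following observation:
\begin{equation} \label{eq:negl}
\text{a countable union of negligible sets contains no cone.}
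\end{equation}
Indeed, start with a pointed tree inside the cone, and use $\DC$ to choose a decreasing
sequence of pointed trees whose $n$th term avoids the $n$th set. By compactness these
trees have a common branch.

Let $\WO$ be the set of codes for countable ordinals, and let $|w|$ be the ordinal coded
by $w$. We say that $h\colon\R\to\omega_1$ is an \emph{$\cE$-function} if
$\{(x,w)\colon w\in\WO\wedge|w|<h(x)\}\in\cE$. An invariant function is \emph{tame} if it
agrees on a cone with an invariant $\cE$-function.

\begin{lemma} \label{lem:press}
Let $f\colon\R\to\omega_1$ be invariant, and let $h_n$, $n<\omega$, be $\cE$-functions,
not necessarily invariant. If $f(x)\in\{h_n(x)\colon n<\omega\}$ for a cone of $x$, then
$f$ is tame.
\end{lemma}

\begin{proof}
Suppose $f$ is not tame. By \eqref{eq:negl} it suffices to show that each set
$P_n=\{x\colon h_n(x)=f(x)\}$ is negligible. Given a pointed tree $T$, put
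\[
h(x)=\min\{h_n(y)\colon y\in[T]\wedge y\equiv_T x\}
\]
for $x\geq_T T$, and $h(x)=0$ otherwise. This is an invariant $\cE$-function, so by $\TD$
we have $h\neq f$ throughout some cone. The set of $y\in[T]$ in that cone with
$h_n(y)=h(y)$ is cofinal, belongs to $\cE$, and is disjoint from $P_n$. It contains the
branches of a pointed subtree of $T$.
\end{proof}

\begin{lemma} \label{lem:tame}
Every invariant function $f\colon\R\to\omega_1$ is tame.
\end{lemma}

\begin{proof}
Suppose not, and let $f$ be a counterexample which is least with respect to comparison on
a cone. Let
\[
Y=\{(x,w)\colon w\in\WO\wedge|w|<f(x)\}.
\]
By Lemmas~\ref{lem:interior} and~\ref{lem:bound} there is a $W\in\cE$ which has every
$Y^z$ as a section. Define
\[
h_u(x)=\sup\{|w|+1\colon w\in\WO\wedge\exists x'\equiv_T x\ (x',w)\in W_u\}
\]
if this ordinal is countable, and $h_u(x)=0$ otherwise. Each $h_u$ is invariant, and the
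relation $|w|<h_u(x)$ in the variables $u,x,w$ belongs to $\cE$. If $W_u=Y^z$ then
$h_u\leq f$ everywhere, and since $f$ is not tame, $h_u<f$ on a cone.

We claim that
\begin{equation} \label{eq:cof}
\text{if $h$ is invariant and $h<f$ on a cone, then for some $u$, $h<h_u<f$ on a cone.}
\end{equation}
By the choice of $f$, the function $h$ is tame. So for large enough $z$ the set
\[
\{(x,w)\colon x\geq_T z\wedge w\in\WO\wedge|w|\leq h(x)\}
\]
belongs to $\cE_z$ and is contained in $Y$. It is therefore contained in $Y^z$, and any
$u$ with $W_u=Y^z$ is as required.

Let $H(x)=\{h_u(x)\colon u\leq_T x\}$, a countable set of ordinals which depends only on
the degree of $x$. Let $g(x)=\sup(H(x)\cap f(x))$, so that $g\leq f$. If $g<f$ on a cone,
take $u$ as in \eqref{eq:cof} for $h=g$. For large $x$ we then have
$h_u(x)\in H(x)\cap f(x)$ and $h_u(x)>g(x)$, which is absurd. So $g=f$ on a cone.

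On this cone $\sup H(x)\geq f(x)$. There let $f^+(x)$ be the least member of
$H(x)\cup\{\sup H(x)\}$ which is at least $f(x)$, and put $f^+=0$ elsewhere. Apply
Lemma~\ref{lem:press} to the $\cE$-functions $x\mapsto\sup H(x)$ and
$x\mapsto h_{\Phi_n^x}(x)$, the latter being $0$ where $\Phi_n^x$ is not total. It shows
that $f^+$ is tame. No member of $H(x)$ lies in the interval $[f(x),f^+(x))$, so
\[
f(x)=\sup(H(x)\cap f^+(x))
\]
on a cone. Thus $f$ is tame, a contradiction.
\end{proof}

Now fix an arbitrary set $A\subseteq\R$, and put
\[
J_A(x)=\{i\colon\Phi_i^x\text{ is total and belongs to }A\},\qquad J(x)=x\oplus J_A(x).
\]
If $y\leq_T x$ then $J(y)\leq_T J(x)$.

\begin{lemma} \label{lem:jump}
There is a function $K\colon\R\to\R$ with graph in $\cE$ such that $J(x)\leq_T K(x)$ on a
cone.
\end{lemma}

\begin{proof}
Let $\omega_1^y$ be the least ordinal not recursive in $y$. The function
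$x\mapsto\omega_1^{J(x)}$ is invariant. By Lemma~\ref{lem:tame} it agrees with an
invariant $\cE$-function $h$ on the cone above some $x_0$. Define $R\in\cE$ by
\[
y\in R_x\Leftrightarrow\forall t\geq_T x\ \ \omega_1^{y\oplus t}\leq h(t).
\]
For $x\geq_T x_0$ we have $J(x)\in R_x$, since $J(x)\oplus t\leq_T J(t)$ for all
$t\geq_T x$.

Every section $R_x$ is countable. For otherwise it contains the branches of a perfect tree
$S$. Let $t=S\oplus x$, and choose $y\in[S]$ so that $y\oplus S$ computes a code for the
ordinal $h(t)$. Then $\omega_1^{y\oplus t}>h(t)$, contrary to $y\in R_x$.

Wellorder the sections of $R$ using (\ref{e5}). For $x\geq_T x_0$ let $\rho(x)<\omega_1$
be the position of $J(x)$ in $R_x$, and let $\xi(x)=\min\{\rho(y)\colon y\equiv_T x\}$. By
Lemma~\ref{lem:tame} again, $\xi$ agrees on a cone with an invariant $\cE$-function $k$.
Let $K_e(x)$ be the element of $R_{\Phi_e^x}$ in position $k(x)$ if there is one, and the
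zero sequence otherwise. The function $K(x)=\bigoplus_e K_e(x)$ has graph in $\cE$. For a
cone of $x$, some $K_e(x)$ equals $J(y)$ for a real $y\equiv_T x$. Hence
$J(x)\leq_T K(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dich}]
We must show that $A\in\cE$. Let $K$ be as in Lemma~\ref{lem:jump}, and let $P_e$ be the
set of $x$ for which $\Phi_e^{K(x)}$ is the characteristic function of $J_A(x)$. The union
of the $P_e$ contains a cone. By \eqref{eq:negl} there are $e$ and a pointed tree $T$ such
that every pointed subtree of $T$ has a branch in $P_e$. We claim that $y\in A$ iff
\begin{equation} \label{eq:def}
\exists i\ \exists\text{ pointed }T'\subseteq T\ \forall x\in[T']\
\bigl(\Phi_i^x=y\wedge\Phi_e^{K(x)}(i)=1\bigr).
\end{equation}

If \eqref{eq:def} holds, then any $x\in[T']\cap P_e$ shows that $y\in A$. Conversely, let
$y\in A$. Partition $\{x\in[T]\colon x\geq_T y\}$ according to the least $i$ with
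$\Phi_i^x=y$, and according to whether $\Phi_e^{K(x)}(i)=1$. There are countably many
pieces, all in $\cE$. One of them is cofinal, and so contains $[T']$ for a pointed
$T'\subseteq T$. Since $[T']$ meets $P_e$ and $y\in A$, we have $\Phi_e^{K(x)}(i)=1$ on
this piece. This proves the claim. Condition \eqref{eq:def} is projective in the graph of
$K$, so $A\in\cE$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gap}]
Let $U$ be a universal $\Gamma$ set, and suppose that $A$ is not determined. We may work
in $L(A,U,\R)$, and so assume $\DC$. By Fact~\ref{fact:env}(a), $A\notin\Env(\Gamma)$. By
Theorems~\ref{thm:env} and~\ref{thm:dich} there is a surjection
$\pi\colon\R\to\Env(\Gamma)$. The image of the cone measure under
$x\mapsto\{\pi(y)\colon y\leq_T x\}$ is a fine, countably complete ultrafilter on the
countable subsets of $\Env(\Gamma)$. Now apply Fact~\ref{fact:env}(b).
\end{proof}

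\section{Inner Models of $\AD_\R$} \label{sec:adr}

In this section we derive Theorem~\ref{main} from Theorem~\ref{gap}.

A self-justifying system can be listed, with repetitions, as $\langle A_n\rangle$ so that
indices for the complement and the norm relations of $A_n$ are given by fixed recursive
functions. We call the resulting set $B=\{(n,x)\colon x\in A_n\}$ a \emph{code}. The
clopen sets provide one example. A code and its complement are Wadge equivalent, and both
have scales which are projective in the code without parameters. A countable union of
self-justifying systems is again one. So under $\DC$, any countably many codes are Wadge
reducible to a single code.

We need three known theorems.

\begin{fact}[Kechris--Woodin] \label{fact:kw}
Assume $\ZF+\DC$ and that all Suslin sets are determined. If $B$ is a code, then
$L(B,\R)\models\AD^+$.
\end{fact}

\begin{fact}[Woodin] \label{fact:s21}
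Assume $\ZF+\AD^++V=L(\mathcal{P}(\R))$, and let $B$ be a code. Then $\Sigma^2_1(B)$ is
inductive-like and has the scale property, and the relation ``$y$ is ordinal definable
from $B$ and $x$'' is $\Sigma^2_1(B)$. The formulas witnessing these statements do not
depend on the model.
\end{fact}

\begin{fact}[Martin, Woodin; see \cite{Larson}] \label{fact:mw}
Assume $\ZF+\DC_\R+\AD$. If every set of reals is Suslin, then $\AD_\R$ holds.
\end{fact}

The first two facts are the usual relativizations to a self-justifying system.
Fact~\ref{fact:kw} is proved in \cite{KW} for $L(\R)$, by an induction based on the
pattern of scales. The same pattern holds over a code (see \cite{ST}), and $\AD^+$ follows
from $\Sigma_1$-reflection to the Suslin co-Suslin sets \cite{SteelTrang}. For
Fact~\ref{fact:s21} see \cite{SteelTrang} and \cite[Theorem 1.4]{Trang}.

\begin{lemma} \label{lem:step}
Assume $\ZF+\DC+\TD+\neg\AD$. For every code $B$ there is a code $B'\geq_W B$ with the
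following property. If $C\geq_W B'$ is a code, then in $L(C,\R)$ the set $B'$ is not
ordinal definable from $B$ and a real.
\end{lemma}

\begin{proof}
Let $\cN$ be the family of models $L(C,\R)$ for codes $C\geq_W B$. It is countably
directed under inclusion, and by Facts~\ref{fact:suslin} and~\ref{fact:kw} its members
satisfy $\AD^+$. For a $\Sigma^2_1(B)$ formula $\phi$, let $\phi^N$ be the set it defines
in $N\in\cN$. These sets increase with $N$. Let $\Gamma$ consist of the sets
$\bigcup_{N\in\cN}\phi^N$. By countable directedness, $\Gamma$ is closed under recursive
substitutions, finite unions and intersections, number quantifiers and $\exists^\R$. It
has the universal set $U=\bigcup_N U^N$, where $U^N$ is the standard universal
$\Sigma^2_1(B)$ set of $N$.

We check that $\Gamma$ has the scale property. By Fact~\ref{fact:s21}, fixed
$\Sigma^2_1(B)$ formulas define in each $N$ the relations $\leq_n^*$, $<_n^*$ of a scale
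on $U^N$. If $N\subseteq N'$, these relations persist from $N$ to $N'$. So each norm of
$N'$ orders $U^N$ as the corresponding norm of $N$ does, and places $U^N$ below
$U^{N'}\setminus U^N$. Any sequence from $U$ lies in a single $U^N$. It follows that the
unions of these relations define a $\Gamma$-scale on $U$.

Next we show that $U$ belongs to a self-justifying system. Suppose first that whenever
$p\colon\R\to U$ is continuous, its range lies in a single $U^N$. Each
$\Sigma^2_1(B)^N$ is closed under $\forall^\R$, uniformly in $N$, and so $\Gamma$ is
closed under $\forall^\R$. Thus $\Gamma$ is inductive-like, and Theorem~\ref{gap} applies.

Otherwise, fix a continuous $p\colon\R\to U$ whose range lies in no $U^N$. Then
\[
x\notin U\Leftrightarrow\forall y\ \ p(y)<_0^* x.
\]
Let $\bG_0=\bG$, $\bG_{2n+1}=\forall^\R\bG_{2n}$ and $\bG_{2n+2}=\exists^\R\bG_{2n+1}$.
The displayed equivalence shows that the dual of $\bG_0$ is contained in $\bG_1$. By
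induction, the dual of $\bG_n$ is contained in $\bG_{n+1}$. Also by induction, each
$\bG_n$ has the scale property. This follows from the periodicity theorems \cite[6C]{Mos},
since at each stage the sets whose determinacy is required are Suslin. Using $\DC$ we
obtain a self-justifying system inside $\bigcup_n\bG_n$ which contains $U$.

In either case, let $B'\geq_W B$ be the code of a self-justifying system containing $U$.
Let $D(x)$ be the set of reals which are ordinal definable from $B$ and $x$ in some
$N\in\cN$. The relation $y\in D(x)$ is in $\Gamma$. The first norm on $U$ induces a
prewellordering of $D(x)$. Each of its classes consists of reals ordinal definable from
$B,x$ in a single $N$, and so is countable. This prewellordering belongs to $L(B',\R)$,
which satisfies $\AD$, and under $\AD$ the reals are not a wellordered union of countable
sets. Hence $D(x)\neq\R$ for all $x$.

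The relation $y\notin D(x)$ has a scale projective in $B'$. So there is a function $F$,
projective in $B'$, with $F(x)\notin D(x)$ for all $x$. Suppose that in some $N\in\cN$ the
set $B'$ were ordinal definable from $B$ and a real. Then $F$ would be ordinal definable
there from $B$ and some real $z$. This gives $F(z)\in D(z)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose $A$ is not determined. Passing to $L(A,\R)$, we may assume $\DC$. Choose codes
$B_n$ so that $B_{n+1}$ is related to $B_n$ as in Lemma~\ref{lem:step}, and choose a code
$C$ to which they are all Wadge reducible. Let $N=L(C,\R)$, a model of $\AD^+$, and let
$\Lambda$ be the collection of sets Wadge reducible to some $B_n$. In $N$ this is the
collection of all sets of Wadge rank below a certain ordinal, so it is ordinal definable
there.

Let $X\in L(\Lambda,\R)$ be a set of reals. Then $X$ is ordinal definable in $N$ from
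finitely many reals and members of $\Lambda$, and hence from some $B_n$ and a real. By the
choice of $B_{n+1}$, this set is not Wadge reducible to $X$ or to its complement. By
Wadge's lemma in $N$ we get $X\leq_W B_{n+1}$. Thus the sets of reals in $L(\Lambda,\R)$
are exactly those in $\Lambda$. They are determined, and they are Suslin in
$L(\Lambda,\R)$ because each $B_n$ has a scale projective in $B_n$. By
Fact~\ref{fact:mw}, $L(\Lambda,\R)\models\AD_\R$.
\end{proof}

\section{Countable Borel Equivalence Relations} \label{sec:cber}

We return to the question of \cite{CFJ}, for the pointclass of all sets. The games here
are the usual ones, and no recoding of the space is allowed.

\begin{theorem} \label{thm:cber}
Assume $\ZF+\DC_\R$, and suppose there is no inner model of $\AD_\R$ containing all the
reals. Let $E$ be a countable Borel equivalence relation on $2^\omega$ or $\ww$. If every
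$E$-invariant set is determined, then $\AD$ holds.
\end{theorem}

\begin{proof}
By Theorem~\ref{main} it is enough to prove $\TD$. Choose $r$ so that $E$ is
$\Delta^1_1(r)$. If $x\mathrel{E}y$, then by the effective perfect set theorem $x\oplus r$
and $y\oplus r$ are hyperarithmetically equivalent. Their hyperjumps $\cO^{x\oplus r}$ and
$\cO^{y\oplus r}$ are therefore Turing equivalent.

Let $A$ be Turing invariant. The set $\{x\colon\cO^{x\oplus r}\in A\}$ is $E$-invariant,
and so determined. Suppose player I has a winning strategy $\sigma$. The other case is the
same, with the complement of $A$ in place of $A$. For $y\geq_T\sigma\oplus r$, the run $x$
of $\sigma$ against $y$ satisfies $x\oplus r\equiv_T y$, and so $\cO^y\in A$. By the
relativized form of Macintyre's inversion theorem \cite{Macintyre} (see also \cite{JS}),
every Turing degree above $\cO^{\sigma\oplus r}$ is the degree of $\cO^y$ for some
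$y\geq_T\sigma\oplus r$. So $A$ contains a cone.
\end{proof}

\section{Conclusion} \label{sec:conclusion}

Theorem~\ref{gap} shows that under $\TD$ a failure of $\AD$ cannot first appear at the end
of the envelope of a scaled inductive-like pointclass. What we have not excluded is that
it appears above a tower of self-justifying systems of uncountable cofinality, in which
Lemma~\ref{lem:step} applies at every stage. At such a limit there is no evident way to
choose the scales coherently. A limit of the same kind is the known obstacle to proving
that $\AD$ implies $\AD^+$ (see \cite{Larson}).

\begin{question}
Does $\ZF+\DC_\R+\TD+\neg\AD$ imply that there is an inner model of
$\AD_\R+{}$``$\Theta$ is regular'' containing all the reals?
\end{question}

The proof of Theorem~\ref{thm:dich} avoids pointed trees for arbitrary sets, but it does
not produce them. By Theorem~\ref{main}, a negative answer to the next question would
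require a model of $\AD_\R$.

\begin{question}
Does $\ZF+\DC_\R+\TD$ imply that every subset of $2^\omega$ which is cofinal in the Turing
degrees contains the branches of a pointed tree?
\end{question}

Finally, Lemma~\ref{lem:tame} applies $\TD$ to sets which may be much more complicated
than the game in question. It would be interesting to have a local version.

\begin{question}
Suppose that every invariant set projective in $A$ is determined, and that there is no
inner model of $\AD_\R$ containing all the reals. Must $A$ be determined?
\end{question}

\end{document}
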